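\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{oq}[theorem]{Open Question}

\def\eps{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tO}{\tilde O}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\Id}{\mathrm{Id}}

\title{Optimal Short Cycle Removal and\\ the Hardness of Approximating the Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Short cycle removal, due to Abboud, Bringmann, Khoury, and Zamir (STOC 2022), reduces triangle finding in $\sqrt n$-degree graphs to graphs with few short cycles. We strengthen it in two ways, starting from the same triangle problems.
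\begin{itemize}
\item \textbf{Optimal removal:} We bring the number of $k$-cycles down from $n^{k/2+(\omega-1)/4+\eps}$ to $n^{k/2+\eps}$, essentially the count in a random graph. This count was previously reached only from 3SUM and Exact Triangle, whose hardness hypotheses have since been refuted. The conditional lower bound for $4$-cycle detection rises from $m^{1.1194}$ to $m^{5/4-o(1)}$.
\item \textbf{Girth:} We remove \emph{all} short cycles, while turning triangles into $9$-cycles. Consequently, no constant-factor approximation of the girth runs in $m^{1+o(1)}$ time, unless triangles in $\sqrt n$-degree graphs can be detected in $O(n^{2-\eps})$ time. Only factors below $5/3$ were ruled out before.
\end{itemize}
\end{abstract}

\section{Introduction}

The hard part of an inapproximability result in P is creating a gap. For distance problems in undirected graphs one usually starts from triangle finding. The gap is then limited by the other short cycles of the input, which an approximation algorithm may confuse with triangles. Abboud, Bringmann, Khoury, and Zamir~\cite{ABKZ22} addressed this with \emph{short cycle removal}. Their reductions start from the following two problems, and so do ours.

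\begin{hypothesis}[All-Edge Triangle]\label{hyp:ae}
For no $\eps>0$ can a randomized $O(n^{2-\eps})$-time algorithm report all edges that lie in triangles in an $n$-node graph of maximum degree at most $\sqrt n$.
\end{hypothesis}

\begin{hypothesis}[Triangle Detection]\label{hyp:det}
The same holds for deciding whether such a graph has a triangle.
\end{hypothesis}

Such a graph may have about $n^{k/2+1/2}$ cycles of length $k$, while a random one has about $n^{k/2}$. The main theorem of~\cite{ABKZ22} rests on reducing the count to $n^{k/2+(\omega-1)/4+\eps}$, where $\omega$ is the matrix multiplication exponent. This is $n^{k/2+1/4+\eps}$ even if $\omega=2$.

Abboud, Bringmann, and Fischer~\cite{ABF23} and Jin and Xu~\cite{JX23} reached the random count by starting from 3SUM, and Chan and Xu~\cite{CX24} did so from Exact Triangle. These reductions use the arithmetic of the source problem and do not apply to a given graph. Alman and Vassilevska Williams~\cite{AV26} have now refuted the hypotheses behind them, which brings back the original question.

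\begin{oq}[Optimal Removal]\label{oq:opt}
Can worst-case triangle finding be reduced to graphs with no more short cycles than a random graph?
\end{oq}

The second question is posed in~\cite{ABKZ22}.

\begin{oq}[Girth]\label{oq:girth}
Is there a constant-factor approximation of the girth in $m^{1+o(1)}$ time?
\end{oq}

A $C$-approximation is known in $\tO(m+n^{1+O(1/C)})$ time~\cite{KRSVZ22,KRV26}. The known lower bounds apply only to factors below $5/3$. They are $m^{1.1194}$ under Hypothesis~\ref{hyp:det}~\cite{ABKZ22}, and $m^{6/5-o(1)}$ under a strengthened 3SUM hypothesis~\cite{KRV26}.

\paragraph{The Random Graph Barrier.}
An answer to the first question does not settle the second. A girth algorithm returns a single number, so one stray short cycle makes its answer useless. A random graph of degree $D$ has about $D^k$ cycles of length $k$, and for $k\ge5$ we cannot afford to find and delete them. We therefore need graphs with \emph{fewer} short cycles than random ones, built without locating the cycles.

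\subsection{First Result: Removing Most $k$-Cycles, Optimally}

\begin{theorem}[Optimal Short Cycle Removal]\label{thm:main1}
For every $\gamma>0$ there is an $\eps>0$ and a randomized $O(n^{2-\eps})$-time algorithm with the following guarantee. Given an $n$-node graph $G$ of maximum degree at most $\sqrt n$, it returns a set $E'\subseteq E(G)$ and subgraphs $G_1,\dots,G_s$ such that, with high probability:
\begin{itemize}
\item An edge lies in a triangle of $G$ if and only if it is in $E'$ or lies in a triangle of some $G_i$.
\item The numbers $n_i=|V(G_i)|$ satisfy $n^{2/3}\le n_i\le n$ and $\sum_i n_i\le n^{1+\gamma}$.
\item For all $k\ge4$, each node of $G_i$ starts at most $n^{k/2+\gamma}/n_i$ closed walks of length $k$. In particular, $G_i$ has at most $n^{k/2+\gamma}$ cycles of length $k$.
\end{itemize}
\end{theorem}

The exponent $k/2$ is the right one: for even $k$, any graph containing a subgraph of average degree $\bar d$ has at least $\bar d^{\,k}$ closed $k$-walks. Random slicing (Section~\ref{sec:cons}) turns the $G_i$ into graphs of degree $O(n^\alpha)$ with $n^{k\alpha+\gamma}$ cycles of length $k$ in expectation. The corresponding bound in the main theorem of~\cite{ABKZ22} is $n^{k\alpha+(\omega-1)/4+\eps}$. We pay a factor $n^\gamma$ in the total size.

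\paragraph{Applications.}
The $m^{1.1194}$ bound of~\cite{ABKZ22}, which would become $m^{7/6}$ if $\omega=2$, improves as follows.

\begin{corollary}[Hardness for $4$-Cycle Detection]\label{cor:det}
Under Hypothesis~\ref{hyp:det}, for all $\eps,\delta>0$, none of the following can be done in $O(m^{5/4-\eps})$ time on $m$-edge graphs: detecting a $4$-cycle, detecting a triangle in a $4$-cycle-free graph, and $(5/3-\delta)$-approximating the girth.
\end{corollary}

We also obtain, from Hypothesis~\ref{hyp:ae} alone, two bounds that were derived from 3SUM in~\cite{ABF23,JX23}. The first matches the upper bound in~\cite{JX23}.

\begin{corollary}[Hardness for Enumeration and Distance Oracles]\label{cor:ae}
Under Hypothesis~\ref{hyp:ae}, for all $\eps,\delta>0$ and integers $k\ge2$:
\begin{itemize}
\item $4$-cycles cannot be enumerated with $n^{o(1)}$ delay after $O(n^{2-\eps})$ or $O(m^{4/3-\eps})$ preprocessing time.
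\item The distances of $m$ given pairs in an $m$-edge graph cannot be $(k-\delta)$-approximated in $O(m^{1+\frac1{2k-1}-\eps})$ time.
\end{itemize}
\end{corollary}

\subsection{Second Result: Removing \emph{all} Short Cycles}

\begin{theorem}[Removing All Short Cycles]\label{thm:main2}
For every $k\ge9$ there is a $\delta=2^{-O(k)}>0$ with the following property. Suppose that $m$-edge graphs containing a $9$-cycle can be distinguished in $O(m^{1+\delta})$ time from $m$-edge graphs with no cycle of length at most $k$. Then Hypothesis~\ref{hyp:det} is false.
\end{theorem}

Taking $k=\lceil 9C\rceil$ answers Question~\ref{oq:girth}.

\begin{corollary}[Hardness of Approximation for Girth]\label{cor:girth}
Under Hypothesis~\ref{hyp:det}, for every $C\ge1$ there is a $\delta>0$ such that the girth of an undirected, unweighted graph cannot be $C$-approximated in $O(m^{1+\delta})$ time.
\end{corollary}

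The main open question of~\cite{ABKZ22} asks for this gap with a triangle in the yes-case. We get a $9$-cycle, which suffices for the girth but leaves that question open for $k\ge5$. We also do not claim that our $\delta$ is tight.

\section{Technical Overview}

Let $d=\sqrt n$. Brute force spends $d$ time per edge, so any step that disposes of edges in polynomially less time per edge is progress.

\paragraph{Recursing on Dense Pieces.}
If a node $v$ lies on too many $4$-cycles, then a small set $Y$ of nodes has unusually many neighbors in $N(v)$. We try to list the triangles through the edges between $Y$ and $N(v)$. This is cheap unless some small set of nodes has internal degree close to $d$. Such a set may be far too sparse for matrix multiplication to help, so we recurse on it instead. The number of nodes drops polynomially while the degree bound stays $d$, so the recursion has constant depth.

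\paragraph{Winding Three Times.}
The slicing of~\cite{ABKZ22} hashes nodes into buckets. Each edge is copied once for every bucket that the third node of a triangle might occupy. We wind this construction three times around the three parts, with fresh buckets each time, so that a triangle becomes a $9$-cycle. Any other short cycle needs a cyclic chain of collisions: nodes $x_1,\dots,x_p$ of one part such that each shares some bucket with the next, and $x_p$ with $x_1$. With $B$ buckets this has probability $B^{-p}$. That is the rate of a random graph, and it is just too high.

\paragraph{Fewer Cycles Than Random: Twisted Buckets.}
Suppose that buckets are elements of a group, and that with constant probability two buckets of a node differ by a prescribed group element. If this happens at every node of a chain, and the prescribed elements do not multiply to the identity, then the chain cannot close. Otherwise it closes at the usual rate. The probability thus drops to $(1-\rho)B^{-p}$ for a constant $\rho>0$, and repeating this in $\Theta(\log n)$ coordinates gains a small polynomial factor. A triangle is unaffected, because each of its chains consists of a single node. The small gain suffices because Theorem~\ref{thm:main1} loses only $n^\gamma$.

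\paragraph{Keeping the Twist From Cancelling.}
The prescribed elements could cancel along a cycle that goes out and comes back. To prevent this, we map our graph to a small algebraic \emph{base graph}, and delete edges until the map is locally injective. The prescribed elements depend on the location in the base graph, in such a way that every short cycle spells a nonempty reduced word.

\section{Further Related Work}

Random slicing, the plan of removing dense pieces, the output-sensitive listing of $4$-cycles, and the reductions behind Corollaries~\ref{cor:det} and~\ref{cor:ae} come from~\cite{ABKZ22}; the parameters in Corollary~\ref{cor:ae} follow~\cite{JX23}. Listing triangles along a low-degree ordering goes back to Chiba and Nishizeki~\cite{CN85}.

Our base graph is a coset graph of elementary matrices, in the spirit of Margulis~\cite{Mar82} and of Kaufman and Oppenheim~\cite{KO18}. Its analysis uses the levels of Cartier and Foata~\cite{CF69}. Locally injective random maps into graphs of high girth are used in extremal graph theory, for example in~\cite{FKP15}. The twisted buckets were suggested by the Behrend and Ruzsa--Szemer\'edi constructions~\cite{Beh46,RS78}, in which intended cycles survive and accidental ones do not. The proof of Lemma~\ref{lem:psi} is the exposure argument of Broder and Shamir~\cite{BS87}, and the term ``tangle'' is borrowed from Friedman~\cite{Fri08}.

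\section{Preliminaries}

Graphs are undirected, and $N(v)$ is the neighborhood of $v$. The notation $\tO$ hides polylogarithmic factors, and $n$ is large in terms of all constants. Adjacency tests and edge deletions take $\tO(1)$ time. A walk is \emph{non-backtracking} if consecutive edges are distinct. For a closed walk this includes the last and first edges.

By padding, we assume that $d=\sqrt n$ is an integer. In the applications we also assume that $G$ is tripartite, with parts $X_0,X_1,X_2$ indexed modulo $3$. This changes $n$ by a constant factor: take three copies of the nodes, join copies of adjacent nodes in different parts, and pad again.

For a graph with adjacency matrix $A$ and maximum degree at most $d$, let
\[ w(v)=\sum_u|N(u)\cap N(v)|^2=\|A^2e_v\|^2 \]
be the number of closed $4$-walks from $v$. Since $\|A\|\le d$ and $\|Ae_u\|\le\sqrt d$,
\begin{equation}\label{eq:walks}
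(A^\ell)_{vv}\le d^{\ell-4}\,w(v)\quad(\ell\ge4),\qquad (A^\ell)_{uv}\le d^{\ell-5/2}\sqrt{w(v)}\quad(\ell\ge3).
\end{equation}

\section{Removing Most $k$-Cycles}

We describe one round of the recursion, then prove Theorem~\ref{thm:main1} and its corollaries.

\subsection{Dense Piece Removal}

\begin{lemma}\label{lem:round}
Let $L=1+\ln d$, $2\le R\le d^{1/6}$, and $K\ge2LR^3$. Given a graph $G$ with $\nu\le d^2$ nodes and maximum degree at most $d$, in $\tO(\nu d^2/R)$ time we can output a list of triangles, a collection of subgraphs called pieces, and a spanning subgraph $G_0$ such that, with high probability:
\begin{itemize}
\item Every triangle is listed, or lies in a piece, or lies in $G_0$.
\item Each piece has at most $8LR^4\nu/K$ nodes, and the pieces have at most $2R^5\nu$ nodes in total.
\item In $G_0$, every node has $w(v)\le Kd^4/\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
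We delete edges from $G$ by two operations, and $G_0$ is what remains. Before an edge is deleted, every current triangle through it is listed or put in a piece. This gives the first item. Each operation costs $\tO(d/R)$ per deleted edge, which sums to $\tO(\nu d^2/R)$.

\paragraph{Removing a dense set.}
Suppose that $G[S]$ has minimum degree above $d/R^2$. Compute all nonempty sets $N(u)\cap S$ by scanning the edges at $S$, and let
\[ S^+=S\cup\{u:|N(u)\cap S|>d/R^3\}. \]
Then $|S^+|\le2R^3|S|$. Output $G[S^+]$ as a piece. For each $u\notin S^+$, list the triangles formed with two nodes of $N(u)\cap S$. Then delete the edges of $G[S]$.

The time is $\tO(R^3|S|d+|S|d\cdot d/R^3)=\tO(|S|d^2/R^3)$, and at least $|S|d/(2R^2)$ edges are deleted. As $G$ has at most $\nu d/2$ edges, the sets $S$ have total size at most $R^2\nu$. So the pieces have total size at most $2R^5\nu$.

\paragraph{Removing a heavy node.}
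Suppose that $w(v)\ge Kd^4/(2\nu)$. Let $X=N(v)$ and $c(u)=|N(u)\cap X|$. In $\tO(d^2)$ time, compute all nonempty sets $N(u)\cap X$ and the numbers
\[ f(j)=\sum_{u:\,c(u)\ge j}c(u)\le d^2\qquad(1\le j\le d). \]
Let $\tau$ maximize $\tau f(\tau)$, and write $f=f(\tau)$. Then $w(v)=\sum_jf(j)\le L\tau f$. Using $f\le d^2$, $\tau\le d$, and $\nu\le d^2$, we get
\begin{equation}\label{eq:tau}
\tau\ge\frac{Kd^2}{2L\nu}\ge R^3,\qquad f\ge R^3d.
\end{equation}
Put $Y=\{u:c(u)\ge\tau\}$, $Z=\{u:c(u)\ge\tau/R\}$, and $U=X\cup Z$. These sets stay fixed during the operation. We have $|Y|\le f/\tau$, and there are at least $f/2$ edges between $X$ and $Y$. We will delete all of them in $\tO(fd/R)$ time.

By the choice of $\tau$, we have $\sum_{u\in Z}c(u)=f(\lceil\tau/R\rceil)\le Rf$. Hence $|Z|\le(R/\tau)\min\{Rf,d^2\}$. Also $|X|\le d$, and $d\le2\nu/K$ because $w(v)\le d^3$. With~\eqref{eq:tau}, this gives
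\[ |U|\le2f/R\qquad\text{and}\qquad|U|\le4LR\nu/K. \]

Build $G[U]$ in $\tO(fd/R)$ time, and repeatedly peel off a node with at most $d/R^2$ remaining neighbors. If a nonempty set $S$ is left, remove it as a dense set. The resulting piece has at most $2R^3|U|\le8LR^4\nu/K$ nodes. Order $U$ by peeling time, with $S$ last. Now each node has at most $d/R^2$ later neighbors in $U$.

Next, list the remaining triangles $xyz$ with $x\in X$ and $y\in Y$.
\begin{itemize}
\item For $z\notin Z$, scan all $y\in Y$, $z\in N(y)\setminus Z$, and $x\in N(z)\cap X$. This takes $\tO(|Y|d\tau/R)=\tO(fd/R)$ time.
\item For $z\in Z$, both $xy$ and $xz$ join $X$ to $Z$. So the earliest node of the triangle is the earlier endpoint of a triangle edge between $X$ and $Z$. Scan the at most $Rf$ edges between $X$ and $Z$, and for each one scan the later neighbors of its earlier endpoint. This takes $\tO(Rf\cdot d/R^2)=\tO(fd/R)$ time.
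\end{itemize}
Finally, delete the remaining edges between $X$ and $Y$. Since $c$ attains its maximum at $v$, we have $v\in Y$, and $v$ becomes isolated.

\paragraph{Putting everything together.}
Go over the nodes once. For each $v$, estimate $w(v)$ in the current graph by taking three steps from $v$, each along a uniformly random one of $d$ adjacency-list slots. All three slots are occupied and the walk ends in $N(v)$ with probability $w(v)/d^3$. So $\tO(1+\nu/(Kd))=\tO(d)$ samples distinguish $w(v)>Kd^4/\nu$ from $w(v)<Kd^4/(2\nu)$ with high probability. If the test reports the former, remove $v$ as a heavy node. Deletions never increase $w$, so the third item follows.
\end{proof}

\subsection{Recursing on the Pieces: A Proof of Theorem~\ref{thm:main1}}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
We may assume $\gamma\le1/2$. Set
\[ K=n^\gamma,\qquad J=\lceil1/\gamma\rceil,\qquad \eps'=\frac{\gamma}{10\cdot6^J},\qquad R_j=n^{6^j\eps'}\le n^{\gamma/10}\quad(0\le j\le J). \]
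Start with $G$ at depth $0$. If a graph at depth $j$ has at least $n^{2/3}$ nodes, apply Lemma~\ref{lem:round} with $R=R_j$. Add the edges of the listed triangles to $E'$, output $G_0$ as one of the $G_i$, and recurse on the pieces at depth $j+1$. If the graph has fewer nodes, find its triangle edges by squaring the adjacency matrix, and add them to $E'$.

A piece is smaller than its parent by a factor of at least $K/(8LR_j^4)\ge n^{\gamma/2}$, so the depth is at most $J$. The total number of nodes at depth $j$ is
\[ O\Big(n\prod_{i<j}R_i^5\Big)=O(n^{1-\eps'}R_j)=O(n^{1+\gamma/10}). \]
Hence the calls to Lemma~\ref{lem:round} take $\tO(n^{2-\eps'})$ time per depth. As $\omega<2.38$~\cite{CW90}, the matrix products take $O(n^{1+\gamma/10}\cdot(n^{2/3})^{1.38})=O(n^{1.97})$ time. The first two items of the theorem follow. In $G_i$ we have $w(v)\le n^\gamma d^4/n_i$, so~\eqref{eq:walks} gives the third.
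\end{proof}

\subsection{Consequences of Theorem~\ref{thm:main1}}\label{sec:cons}

\paragraph{Slices.}
Fix one of the $G_i$ and let $F=n_i/d$, so that $n^{1/6}\le F\le d$. Take a parameter $D$ with $n^{\Omega(1)}\le D\le d$, and color each node independently with one of $t=\lceil d/D\rceil$ colors. A \emph{slice} is the subgraph induced by one color class from each part. Each triangle lies in exactly one of the $t^3$ slices.

By Chernoff bounds, with high probability each class has $O(FD)$ nodes, and each node has at most $2D$ neighbors in each class. A slice then has maximum degree at most $4D$, and can be written down in $\tO(FD^2)$ time. A fixed subgraph with $v$ nodes lies in a given slice with probability at most $(D/d)^v$. So, by~\eqref{eq:walks}, in each slice
\begin{equation}\label{eq:slice}
\mathbb{E}[\#\,\ell\text{-cycles}]\le n^\gamma D^\ell\quad(\ell\ge4),\qquad \mathbb{E}[\#\,\text{triangles}]\le\sqrt{n^\gamma F}\,D^3.
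\end{equation}
We call $FD^3$, the cost of brute force, the \emph{budget} of a slice. The budgets of all slices of all the $G_i$ sum to $O(\sum_in_id^2)=O(n^{2+\gamma})$.

For the corollaries, let $\eta=\min\{\eps,1\}$, pick an integer $p\ge1$, and define $D$ by $F=D^{p+\eta}$. A slice has $O(D^{p+1+\eta})$ nodes, $O(D^{p+2+\eta})$ edges, and budget $D^{p+3+\eta}$. It suffices to spend expected amortized time $O(n^{2\gamma}D^{p+3})$ per slice. Indeed, the total is then $O(n^{2+3\gamma-\eta/(6p+6)})$, which is polynomially below $n^2$ for small $\gamma$.

To \emph{split} a slice, replace each $x\in X_0$ by two adjacent nodes. One inherits the edges to $X_1$, and the other the edges to $X_2$. Each triangle becomes a $4$-cycle, and every other $4$-cycle comes from a $4$-cycle of the slice.

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Take $p=2$. We first list the $4$-cycles of all slices of $G_i$, as in~\cite{ABKZ22}. Each of them has two opposite nodes in one color class of one part. Enumerate the $O(n_itD^2)$ two-edge paths whose ends lie in one class; this is $O(D^4)$ per slice. Group the paths by their ends, and then by the part and color of the middle node. Two paths with the same ends form a $4$-cycle of some slice exactly when their middle nodes lie in different parts or in the same class. So the rest of the listing takes time linear in its output.

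Test each edge of each listed cycle for a triangle in its slice, and then delete it from that slice. By~\eqref{eq:slice}, this takes expected time $\tO(n^\gamma D^5)$ per slice. The slices are now $4$-cycle-free. Such a slice has a triangle if and only if its girth is $3$ rather than at least $5$, and if and only if its split has a $4$-cycle. Any of the three algorithms decides this in $O(D^{(4+\eta)(5/4-\eps)})=O(D^5)$ time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
For the first item take $p=1$, and enumerate the $4$-cycles of each split slice. Either preprocessing bound is $O(D^4)$. By~\eqref{eq:slice} and $F\le D^2$, the expected number of outputs is $O(n^\gamma D^4)$. They include all triangles.

For the second item take $p=2k-3$. For each pair of parts, delete the edges between them from the slice and query their endpoints. This takes $O(D^{2k})$ time. If the estimate for an edge is below $2k$, and the edge is not yet known to lie in a triangle of $G$, test it in the slice in $\tO(D)$ time. Every triangle edge is found in this way.

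An edge that fails its test lies on a cycle of length between $5$ and $2k-1$, since the queried distances are even. So the failed tests take expected time $\tO(n^\gamma D^{2k})$ per slice. There are at most $n^{3/2}$ successful tests overall, and $D\le n^{1/(2+2\eta)}$, so their total time is also polynomially below $n^2$.
\end{proof}

\section{Removing All Short Cycles}

Fix $k\ge9$ and a large prime $q$, which will be a small power of $n$. We construct the base graph and the buckets, then transform a single slice, and finally prove Theorem~\ref{thm:main2}.

\subsection{The Base Graph}

Let $\F\supset\F_q$ be the field with $q^{k+1}$ elements. We use $9\times9$ matrices over $\F$, with rows and columns indexed by $\Z_9$. Call $i,j\in\Z_9$ \emph{far} if $j\notin\{i-1,i,i+1\}$. Let $e_i$ be the $i$th unit column vector, and let $f_i$ be the $0/1$ row vector that marks the indices far from $i$. For $z\in\F^9$ and $a\in\F_q$, define the \emph{letter} of type $i$ and coefficient $a$ as
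\[ T_i(a)=\Id+az_i\,e_if_i. \]
Left multiplication by $T_i(a)$ changes only row $i$. Note that $f_ie_j$ is $1$ if $i,j$ are far, and $0$ otherwise. Therefore $\Gamma_i=\{T_i(a):a\in\F_q\}$ is a group, and $\Gamma_i$ commutes with $\Gamma_{i+1}$.

A sequence of at most $k$ letters with nonzero coefficients is \emph{admissible} if its types lie in eight consecutive residues, and any two letters of the same type $i$ are separated by a letter whose type is far from $i$. Its product is taken with later letters on the left.

\begin{lemma}\label{lem:rows}
There is a $z\in\F^9$ such that, for every admissible sequence and every type $i$ occurring in it, row $i$ of the product differs from row $i$ of $\Id$.
\end{lemma}

\begin{proof}
Fix a sequence with product $W$ and a type $i$ in it, and treat the $z_j$ as indeterminates. Rename the eight residues $1,\dots,8$. Two types are then far exactly when they differ by at least $2$. Call a letter even or odd according to its type.

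A \emph{chain} is a nonempty subsequence in which consecutive types are far. Expanding the product, row $i$ of $W-\Id$ is a sum over the chains ending in type $i$. A chain contributes the product of its factors $az_j$, times the nonzero vector $f_{j_0}$, where $j_0$ is its first type. We find a chain whose monomial occurs only once.

The \emph{height} of a letter is the length of a longest chain ending in it. By admissibility, letters of the same type differ in height by at least $2$. If two letters have far types, the later one is higher. This has two consequences.
\begin{itemize}
\item[(i)] Each height has at most one even and at most one odd letter.
\item[(ii)] Even letters of heights $h$ and $h+1$ have far types and occur in this order.
\end{itemize}
Consider the longest chains ending in type $i$. They all end in the same letter, and their $h$th letters have height $h$. Given two of them, choose at each height the even letter if either chain has one, and otherwise their common odd letter. The result is again such a chain. Indeed, two consecutive even choices are covered by (ii), and any other two consecutive choices belong to one of the given chains.

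Hence exactly one of these chains has the maximum number of even letters. A monomial determines the length of its chain and the number of even letters, so the monomial of this chain does not cancel.

Thus row $i$ of $W-\Id$ has an entry that is a nonzero polynomial of degree at most $k$. It vanishes at a random $z$ with probability at most $k/q^{k+1}$, by the Schwartz--Zippel lemma. There are $O(q^k)$ choices of the sequence and of $i$, so a union bound finishes the proof.
\end{proof}

Fix such a $z$. In particular $z_i\ne0$, so $|\Gamma_i|=q$.

\begin{definition}[Base Graph, Blocks, and Cells]
The nodes of the base graph $Q$ at \emph{position} $r\in\Z_9$ are the cosets $\Gamma_{r-1}\Gamma_rM$, for invertible $M$. The edges in \emph{layer} $r$ are the cosets $\Gamma_rM$. Such an edge joins $\Gamma_{r-1}\Gamma_rM$ at position $r$ to $\Gamma_r\Gamma_{r+1}M$ at position $r+1$.

\emph{Block} $s$ consists of layers $s,s+1,s+2$, and its \emph{ends} are positions $s$ and $s+3$. The \emph{cell} $\cell_s(M)$ consists of the number $s$ and the rows of $M$ other than $s,s+1,s+2$.
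\end{definition}

All rows except row $r$ are constant on an edge of layer $r$. So $\cell_s$ is well defined on the edges of block $s$, and it agrees on edges that meet at position $s+1$ or $s+2$. At a node in position $r$, the $q$ edges of layer $r$ have distinct rows $r-1$, and the $q$ edges of layer $r-1$ have distinct rows $r$.

\begin{lemma}\label{lem:base}
The following hold for non-backtracking walks of length at most $k$ in $Q$.
\begin{itemize}
\item[(a)] No closed walk stays within six consecutive layers.
\item[(b)] Suppose that a walk stays within block $s$ and one of the blocks $s\pm3$. Suppose also that its first and last edges lie in block $s$, and that it has an inner node at an end of block $s$. Then its first and last edges have different values of $\cell_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a non-backtracking walk $g_1,\dots,g_\ell$ with $\ell\le k+1$ edges within six consecutive layers. Pick $M_1\in g_1$. If $g_{j+1}$ lies in layer $r$ and is traversed in direction $\pm1$, then it starts at a coset of $\Gamma_{r\mp1}\Gamma_r$ that contains $M_j$. So a letter of type $r\mp1$ takes $M_j$ to some $M_{j+1}\in g_{j+1}$. If $g_j$ also lies in layer $r$, we say that the walk \emph{turns}. The coefficient is then nonzero, since $g_j\ne g_{j+1}$.

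The letters with nonzero coefficients form an admissible sequence. Indeed, after a letter of type $i$, the walk is in layer $i\pm1$ and is moving away from layer $i$. Type $i$ cannot recur before the next turn, and the letter at that turn is far from $i$. Since $M_1$ is invertible, Lemma~\ref{lem:rows} shows that $M_1$ and $M_\ell$ differ in row $i$ whenever some turn has type $i$.

For (a), let $r$ be the highest layer used. Start at an edge of layer $r$, go around, and repeat that edge. The walk turns at position $r+1$, with type $r+1$. So $M_1$ and $M_\ell$ differ in row $r+1$, although they lie in the same edge of layer $r$. This is a contradiction.

For (b), suppose that the inner node is at position $s+3$; the other case is symmetric. The highest layer $r$ used satisfies $s+2\le r\le s+5$, and the walk turns at position $r+1$. So the first and last edges differ in row $r+1$, which is part of $\cell_s$.
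\end{proof}

\subsection{Twisted Buckets}

Let $\rho=3^{-k}$. There are $q^{O(k)}$ cells, and we regard them as the generators of a free group.

\begin{lemma}\label{lem:psi}
There are a finite group $\cG$ with $1\le\ln|\cG|\le2^{O(k)}$ and a constant $C_0=2^{O(k)}$ such that the following holds for every integer $\kappa\ge C_0\ln q$. There are maps $\psi_1,\dots,\psi_\kappa$ from the cells to $\cG$ such that every nonempty reduced word of length at most $k$ is the identity under at most $\alpha\kappa$ of the maps, where $\alpha=\rho^2/(4\ln|\cG|)$.
\end{lemma}

\begin{proof}
Let $\cG$ be the symmetric group on $h$ points, and choose all values of all maps uniformly and independently. Fix a word and a map. Trace an untouched point through the word, exposing values of the permutations as needed, and stop if a previously touched point is reached. Since the word is reduced, each step until then exposes a new value. So we stop with probability $O(k^2/h)$. If we do not stop, the word moves the point.

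Two such trials show that the word is the identity with probability $O(k^4/h^2)$. As $\ln|\cG|\le h\ln h$, this is at most $\alpha/2$ for a suitable $h=2^{O(k)}$. By a Chernoff bound, the word violates the claim with probability at most $e^{-\alpha\kappa/6}$. There are $q^{O(k^2)}$ words, so for a suitable $C_0$ the maps work with probability at least $1/2$.
\end{proof}

Fix such maps for $\kappa=\lceil C_1\ln q\rceil$, where $C_1=2^{O(k)}$ is a sufficiently large constant. Put
\[ P=|\cG|^\kappa,\qquad \cB=\{1,\dots,P^{k+1}\}\times\cG^\kappa,\qquad I=\F^{3\times9},\qquad \Delta=\frac{|I|\,|\cB|}{100}. \]
Then $\Delta\le q^{C_2}$ for a constant $C_2=2^{O(k)}$. The vector $z$, the graph $Q$, and the maps can be found and checked once, in expected time $q^{O(k^2)}\le\Delta$.

\paragraph{Random labels.}
Each node $x\in X_j$ independently receives a uniform \emph{index} $\iota(x)\in I$. It also receives a \emph{bucket} $\beta(x,\sigma)\in\cB$ for every cell $\sigma$ of blocks $j$, $j+3$, and $j+6$. All entries of all buckets are uniform and independent, except for the $\cG$-entries of the nodes in $X_0$.

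For each coordinate $\lambda\le\kappa$ independently, a node $x\in X_0$ picks a uniform \emph{anchor} $s\in\{0,3,6\}$ and a uniform $\xi\in\cG$. The $\lambda$th $\cG$-entry of $\beta(x,\sigma)$ is
\[ \begin{cases}
\xi&\text{if $\sigma$ belongs to block $s$,}\\
\psi_\lambda(\sigma)\,\xi&\text{if $\sigma$ belongs to block $s-3$,}\\
\text{a fresh uniform element}&\text{if $\sigma$ belongs to block $s+3$.}
\end{cases} \]
Each individual bucket is still uniform in $\cB$.

\subsection{Transforming a Slice}

Let $H$ be a tripartite graph of maximum degree at most $\Delta$, labeled as above. For a matrix $M$, let $\iota_j(M)\in I$ consist of the rows whose numbers are congruent to $j+1$ modulo $3$. On an edge of layer $r$, both $\iota_r$ and $\iota_{r+1}$ are well defined.

\paragraph{The graph $H^*$.}
A node of $H^*$ at position $r\in\Z_9$ is a tuple $(x,V,b',b'')$. Here $x\in X_r$, $V$ is a node of $Q$ at position $r$, and $b',b''\in\cB$ are its buckets for blocks $r-2$ and $r-1$. We create an edge in layer $r$ for every choice of
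\begin{itemize}
\item an edge $xy$ of $H$ with $x\in X_r$ and $y\in X_{r+1}$,
\item an edge $g$ of $Q$ in layer $r$, from $V$ to $V'$, with $\iota_r(g)=\iota(x)$ and $\iota_{r+1}(g)=\iota(y)$, and
\item a bucket $b\in\cB$.
\end{itemize}
It joins
\[ \big(x,\ V,\ \beta(y,\cell_{r-2}(g)),\ b\big)\qquad\text{and}\qquad\big(y,\ V',\ b,\ \beta(x,\cell_r(g))\big). \]
Then we \emph{prune}: we simultaneously delete every edge that shares both an endpoint and its base edge $g$ with another edge. Isolated nodes are not stored.

At a fixed node of $H^*$, an incident edge is determined by its edge of $H$. Indeed, the neighbor in $H$ determines the layer, its index contains the row that identifies $g$, and $b$ is stored in the node. So $H^*$ is simple, and its cycles project to closed non-backtracking walks in $H$. Thanks to the pruning, they also project to closed non-backtracking walks in $Q$.

Each edge of $H$ produces at most $3|I||\cB|/q=O(\Delta/q)$ edges. Hence $H^*$ has $O(|V(H)|\Delta^2/q)$ edges, and can be built in $\tO(|V(H)|\Delta^2/q)$ time. This is a factor $q$ below the cost of brute force on $H$.

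\begin{lemma}\label{lem:yes}
If $H$ has a triangle, then $H^*$ has a $9$-cycle with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $x_0x_1x_2$ be a triangle with $x_j\in X_j$, and define $M$ by $\iota_j(M)=\iota(x_j)$. This matrix is uniform, so it is invertible with probability at least $1-2/|\F|$. Put $b_s=\beta(x_s,\cell_s(M))$. Before pruning, the nodes $(x_r,\Gamma_{r-1}\Gamma_rM,b_{r-2},b_{r-1})$, for $r\in\Z_9$, form a cycle.

Suppose that an edge of this cycle over $xy$ is pruned at its endpoint over $x$. Then another neighbor $y'$ of $x$, in the part of $y$, has the same index as $y$ and the same bucket in one specified cell. The labels of $y'$ are independent of those of the triangle. So this has probability at most $\Delta/(|I||\cB|)=1/100$. There are $18$ such events.
\end{proof}

For the no-case we exclude a few small subgraphs, which will be absent from most slices.

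\begin{definition}[Tangles]
Take a connected graph that contains a cycle. Add a path with at least three edges, whose inner nodes are new and whose ends, possibly equal, are old. The result is a \emph{tangle} if it is triangle-free and has at most $k$ nodes.
\end{definition}

\begin{lemma}\label{lem:tangle}
Let $J$ be a connected triangle-free graph with at most $k$ nodes and minimum degree at least $2$. If $J$ contains no tangle, then it is a cycle or some $K_{2,s}$.
\end{lemma}

\begin{proof}
Suppose that $J$ is not a cycle. Take a cycle, leave it along a new edge, and walk until reaching a node seen before. This gives either a second cycle that forms a tangle, or three internally disjoint paths between two nodes $u,u'$. These paths have at most two edges each, since there is no tangle. They have exactly two, since there is no triangle.

Let $y_1,\dots,y_s$, with $s\ge3$, be all the common neighbors of $u$ and $u'$. If $J$ has an edge outside this $K_{2,s}$, the same procedure finds a new path with one or two edges between two of its nodes. By triangle-freeness and the maximality of $s$, we may take this path to be $y_1vy_2$. But then the cycle $uy_1vy_2$ and the path $uy_3u'y_1$ form a tangle.
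\end{proof}

\begin{proposition}\label{prop:no}
Suppose that $H$ has no triangle, no tangle, and at most $q^2\Delta^\ell$ cycles of length $\ell$ for each $4\le\ell\le k$. Then, with probability at least $1-1/q$, the graph $H^*$ has no cycle of length at most $k$.
\end{proposition}

\begin{proof}
A cycle of length at most $k$ projects to closed non-backtracking walks in $H$ and in $Q$. By Lemma~\ref{lem:base}(a), it does not stay within six consecutive layers.

A non-backtracking walk in a $K_{2,s}$ visits the two nodes $u,u'$ alternately, at every second step. The change of position from $u$ to $u'$ is $0$ or $\pm2$. It is determined by their parts, and is undone on the way back. Such a walk stays within four layers. So, by Lemma~\ref{lem:tangle}, the walk in $H$ goes one or more times around a simple cycle $Z$, of some length $\ell\ge4$. The cycle $Z$ meets all three parts, as otherwise the walk would stay in one layer.

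Call such a pair of walks, with matching parts and positions, a \emph{candidate}. There are $q^{O(k)}$ walks of length at most $k$ in $Q$. So the number of candidates with $|Z|=\ell$ is at most $q^{O(k)}\Delta^\ell\le q^{O(k^2)}|\cB|^\ell$. We show that a fixed candidate arises from a cycle of $H^*$ with probability at most
\begin{equation}\label{eq:goal}
|\cB|^{-\ell}\,e^{-\rho\kappa/2}.
\end{equation}
For large enough $C_1$, a union bound then proves the proposition.

\paragraph{The equations.}
Fix a part $X_j$, and cut the candidate at its visits to $X_j$. Each segment lies in a single block $s\equiv j\pmod3$, and has a single cell $\sigma$ of that block. The bucket for block $s$ is stored in all inner nodes of the segment, and is passed along unchanged. So a segment from $x$ to $x'$ forces
\[ \beta(x,\sigma)=\beta(x',\sigma). \]
Consecutive segments have different cells. Either their blocks differ, or Lemma~\ref{lem:base}(b) applies to the two edges at the cut.

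Suppose that $Z$ has $p\ge2$ nodes $x_1,\dots,x_p$ in $X_j$, in cyclic order. Let the $i$th segment go from $x_i$ to $x_{i+1}$, with these subscripts taken modulo $p$, and let $\sigma_i$ be its cell. Call the part \emph{periodic} if $\sigma_{i+p}=\sigma_i$ for all $i$. This is automatic if $Z$ is traversed once.

View the equations as edges between the variables $\beta(x,\sigma)$. A cycle of distinct equations must use a single cell and go all the way around $x_1,\dots,x_p$. Since consecutive cells differ, any $p$ consecutive equations form a forest with $p$ edges. If $\sigma_{i+p}\ne\sigma_i$, then equations $i,\dots,i+p$ form a forest with $p+1$ edges.

\paragraph{Case 1: some part has one node of $Z$, or is not periodic.}
We claim that the equations contain a forest with $\ell+1$ edges. If every part has at least two nodes of $Z$, this was just shown.

Otherwise, let $x$ be the only node of $Z$ in its part. Its two neighbors on $Z$ lie in different parts, as otherwise the walk would stay in one block. So the other two parts have equally many nodes of $Z$, and at least two each because $Z$ is not a triangle. Moreover, each traversal of $Z$ shifts the position by $\pm3$, so neither of these parts is periodic. Together they give a forest with $(\ell-1)+2$ edges.

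The first entries of all buckets are independent and uniform. So the equations hold with probability at most
\[ P^{-(k+1)(\ell+1)}=|\cB|^{-\ell}P^{\ell-k-1}\le|\cB|^{-\ell}/P, \]
which is at most~\eqref{eq:goal}.

\paragraph{Case 2: every part has at least two nodes of $Z$ and is periodic.}
Let $x_1,\dots,x_p$ and $\sigma_1,\dots,\sigma_p$ belong to $X_0$, with subscripts modulo $p$. The equations for $X_1$ and $X_2$, together with the first entries of those for $X_0$, hold with probability $|\cB|^{-\ell}P^p$. It remains to show that the $\cG$-entries for $X_0$ agree with probability at most $P^{-p}e^{-\rho\kappa/2}$.

Fix a coordinate $\lambda$, and condition on the anchors $s_1,\dots,s_p$ of $x_1,\dots,x_p$. Call $x_i$ \emph{rigid} if $s_i$ is an end both of the block of $\sigma_{i-1}$ and of the block of $\sigma_i$. The position at which the walk visits $x_i$ is such an anchor. Hence all $p$ nodes are rigid with probability at least $3^{-p}\ge\rho$.

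For any anchors, the equations hold in this coordinate with probability at most $|\cG|^{-(p-1)}$: reveal the nodes in order, and note that each new node must match one given value. If some $x_i$ is not rigid, then its entries at $\sigma_{i-1}\ne\sigma_i$ are independent and uniform. Revealing the nodes in cyclic order with $x_i$ last then gives probability $|\cG|^{-p}$.

If all nodes are rigid, the $i$th equation reads $\xi_{i+1}=\psi_\lambda(\sigma_i)^{a_i}\xi_i$. Here $a_i=0$ if $s_i=s_{i+1}$, and $a_i=\pm1$ otherwise. So the equations can hold only if $\psi_\lambda$ maps the word
\[ \sigma_p^{a_p}\cdots\sigma_1^{a_1} \]
to the identity. We claim that this word is nonempty and reduced once the zero exponents are dropped.
\begin{itemize}
\item If it were empty, all anchors would be equal. The whole walk would then stay in the two blocks at that anchor, contradicting Lemma~\ref{lem:base}(a).
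\item Suppose that $a_i$ and $a_{i'}$, with $i<i'$, are consecutive nonzero exponents, and that $\sigma_i=\sigma_{i'}$. Then $s_{i+1}=\dots=s_{i'}$, so segments $i,\dots,i'$ stay in the two blocks at this anchor. They form a walk that starts and ends in the same cell, and the last node of segment $i$ is an inner node at an end of its block. This contradicts Lemma~\ref{lem:base}(b).
\end{itemize}

Call $\lambda$ \emph{bad} if $\psi_\lambda$ maps this word to the identity for some choice of rigid anchors. There are at most $3^k$ choices. By Lemma~\ref{lem:psi}, the number of bad coordinates is at most
\[ 3^k\alpha\kappa=\frac{\rho\kappa}{4\ln|\cG|}\le\frac\kappa4. \]
The equations hold with probability at most $|\cG|^{-p+1}$ in a bad coordinate, and at most $(1-\rho)|\cG|^{-p}$ in any other. The coordinates are independent, so the total probability is at most
\[ P^{-p}\cdot e^{\rho\kappa/4}\cdot(1-\rho)^{3\kappa/4}\le P^{-p}e^{-\rho\kappa/2}. \]
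This proves~\eqref{eq:goal}.
\end{proof}

\subsection{A Proof of Theorem~\ref{thm:main2}}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\eta=1/(100kC_2)=2^{-O(k)}$, and let $q$ be a prime in $[n^\eta/2,n^\eta]$. Then $\Delta^k\le n^{1/100}$. Set $\gamma=\delta=\eta/4$.

Apply Theorem~\ref{thm:main1} to $G$, and answer yes if $E'\ne\emptyset$. Otherwise, slice each $G_i$ with $D=\Delta/4$. For each slice $H$, build $H^*$ and run the assumed algorithm on it, amplified to error probability $n^{-10}$ and stopped at its time bound. Unless it reports that there is no short cycle, search $H$ by brute force. Answer yes and stop as soon as a triangle is found, and answer no if none is.

A yes answer is always correct. If $G$ has a triangle and $E'=\emptyset$, then some slice has a triangle. By Lemma~\ref{lem:yes}, we then answer yes with probability at least $3/4-o(1)$.

\paragraph{Few slices are searched in vain.}
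Fix $G_i$, let $F=n_i/d$, and consider a tangle with $v$ nodes. To count its copies in $G_i$, first choose its cycle, of some length $\ell\ge4$, in at most $n^\gamma d^\ell$ ways. Each further node of the initial connected graph has at most $d$ choices. If the added path has $\ell'\ge3$ edges, then by~\eqref{eq:walks} it has at most $d^{\ell'-1}\sqrt{n^\gamma/F}$ choices. So there are at most $n^{3\gamma/2}F^{-1/2}d^v$ copies. The expected number of tangles in a slice is therefore
\[ O(n^{3\gamma/2}F^{-1/2}\Delta^k)=O(n^{3\gamma/2-1/12+1/100})\le1/q. \]

Since $n^\gamma\le q$, \eqref{eq:slice} and Markov's inequality show that a slice violates the cycle bounds of Proposition~\ref{prop:no} with probability $O(1/q)$. By that proposition, the probability that a given slice is triangle-free and is nevertheless searched is $O(1/q)$.

\paragraph{Running time.}
Each $H^*$ has $m=O(F\Delta^3/q)\le n^2$ edges, so $m^\delta\le n^{\eta/2}$. Apart from the one successful search, which takes $O(n)$ time, the expected time per slice is thus $\tO(n^{\eta/2}/q)$ times its budget. The budgets sum to $O(n^{2+\gamma})$, so all slices together take expected time $\tO(n^{2-\eta/4})$. Theorem~\ref{thm:main1} also runs in time polynomially below $n^2$. Stopping after a large constant times the expected time gives an algorithm that refutes Hypothesis~\ref{hyp:det}.
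\end{proof}

\section{On the Hardness of Triangle}

The standard bound for both triangle problems is $O(m^{2\omega/(\omega+1)})$~\cite{AYZ97}, which does not beat $n^2$ on $\sqrt n$-degree graphs even if $\omega=2$. The algorithm of~\cite{AV26} removes the support that our hypotheses drew from 3SUM, APSP, and Zero-Triangle. It applies to lopsided graphs, in which one part has at most $n^{0.12}$ nodes, and later work reaches $\sqrt n$ nodes~\cite{Sub26}. We know of no $O(n^{2-\eps})$-time algorithm for the balanced case in Hypotheses~\ref{hyp:ae} and~\ref{hyp:det}.

Theorems~\ref{thm:main1} and~\ref{thm:main2} are reductions, and hold whatever becomes of the hypotheses. Read as an algorithm, Theorem~\ref{thm:main1} says that to refute either one it suffices to save a fixed polynomial factor on graphs with essentially the random number of $4$-cycles.

\section{Open Questions}

\paragraph{Triangles in the yes-case.}
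Is triangle detection hard in graphs with no cycles of lengths $4,\dots,k$? Our twisted buckets need three blocks per part, and this is why we obtain a $9$-cycle.

\paragraph{Tight bounds.}
Can the exponent $1+2^{-O(C)}$ in Corollary~\ref{cor:girth} be raised to $1+\Omega(1/C)$? Can the $m^{5/4}$ bound for $4$-cycle detection be raised to match the $O(m^{4/3})$ algorithm of~\cite{AYZ97}?

\end{document}
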